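\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{dfn}{Definition}
\newtheorem{Cor}{Corollary}
\newtheorem{Lemma}{Lemma}
\newcommand\C{{\mathbb C}}
\newcommand\Q{{\mathbb Q}}
\newcommand\PP{{\mathbb P}}
\newcommand\Ga{{\mathbb G}_a}
\newcommand\Gm{{\mathbb G}_m}
\newcommand\ha{h_{\rm alg}}
\newcommand\dto{\dashrightarrow}
\newcommand\Gr{\operatorname{Graph}}
\newcommand\bib[1]{\bibitem[#1]{#1}}

\begin{document}

\title{Liouville integrable rational maps have $h_{\rm alg}(f)=0$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Definitions and main results}

\begin{dfn}\label{def}
Let $X\subset\PP^M$ be an irreducible normal complex projective variety
of dimension $N$, for instance $X=\PP^N$. A dominant rational map
$f:X\dto X$ is {\bf Liouville integrable} if it preserves a rational
Poisson structure of generic rank $2n$ and has $N-n$ independent rational
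integrals in involution. More generally, $f$ is {\bf integrable} if there
are independent rational functions $F_1,\dots,F_{N-n}$ and rational vector
fields $v_1,\dots,v_n$, linearly independent at a general point, such that
\begin{equation}\label{int}
F_j\circ f=F_j,\qquad df(v_i)=v_i\circ f,\qquad v_i(F_j)=0,\qquad
[v_i,v_l]=0 .
\end{equation}
\end{dfn}

The first notion is that of Veselov \cite{V1}, and the second is the
discrete form of that of Bogoyavlenskij \cite{Bg}. The first implies the
second. Indeed, at a general point the differentials of the integrals span
a maximal isotropic subspace for the Poisson bivector, so $n$ of their
Hamiltonian vector fields are independent, and these satisfy (\ref{int}).

The {\bf degree} $\deg f$ is the degree of the preimage of a general
hyperplane section. For $X=\PP^N$ it is the degree of the coprime
homogeneous polynomials defining $f$. The {\bf algebraic entropy} of Bellon
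and Viallet \cite{BV} is $\ha(f)=\lim\frac1k\log\deg f^k$.

The link between integrability and slow growth of degrees goes back to
Arnold's notion of complexity \cite{A} and to Veselov \cite{V2}. Computing
$\ha$ has since become a standard test: a map with $\ha>0$ is declared
non-integrable. Behind the test stands the conjecture that Liouville
integrability forces $\ha=0$, with at most quadratic growth of degrees; see
\cite{BV,Be,FH}. This is known for surfaces \cite{Gi,DF}, for maps whose
level sets are curves \cite{Be}, and for maps already known to be
translations on a family of abelian varieties. As far as we know, the
general case has been open, even for symplectic maps of $\C^4$. We prove
the conjecture in all dimensions. We write $a_k\asymp b_k$ if $a_k/b_k$
lies between two positive constants for large $k$.

\begin{theorem}\label{th1}
Every integrable rational map $f$ is birational, and
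$$
\deg f^k\asymp1,\qquad\text{or}\qquad \deg f^k\asymp k,\qquad\text{or}
\qquad \deg f^k\asymp k^2 .
$$
In particular, $\ha(f)=0$.
\end{theorem}

All three cases occur in the plane: take $(x,p)\mapsto(x+p,p)$,
$(x,p)\mapsto(px,p)$, and a translation of infinite order on a rational
elliptic surface.

One cannot drop the rationality of the integrals. To see this, complexify
the example of Bolsinov and Taimanov \cite{BT}. The map
$$
(x_1,x_2,p_1,p_2)\mapsto(x_1^2x_2,\ x_1x_2,\ p_1-p_2,\ 2p_2-p_1)
$$
preserves $\sum dp_i\wedge dx_i/x_i$ and multiplies
$q_\pm=p_1-\frac{1\pm\sqrt5}2p_2$ by $\lambda^{\pm1}$, where
$\lambda=\frac{3+\sqrt5}2$. Let $\wp$ be the Weierstrass function with
periods $2\pi i$ and $\log\lambda$. Then $q_+q_-$ and $\wp(\log q_+)$ are
independent commuting integrals, single-valued and meromorphic on
$\{q_+\ne0\}$. Nevertheless $\ha=\log\lambda>0$.

The proof of Theorem~\ref{th1} also shows that all dynamical degrees of $f$
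equal $1$. By the Dinh--Sibony inequality \cite{DS}, the topological entropy
of $f$ on the whole complex variety $X$ (assumed smooth) is then zero. Read
in the opposite direction, the theorem makes the degree test rigorous:

\begin{Cor}\label{cor1}
If the sequence $k^{-2}\deg f^k$ is unbounded, then $f$ is not Liouville
integrable with respect to any rational Poisson structure.
\end{Cor}

For example, Gubbiotti, Joshi, Tran and Viallet \cite{GJTV} exhibited
four-dimensional maps with two integrals and with cubic or exponential
growth. They conjectured that the exponential ones violate the hypotheses of
the discrete Liouville theorem. For rational structures and integrals,
Corollary~\ref{cor1} confirms this, and gives the same conclusion for the
cubic ones. A necessary condition of a different kind, in terms of
difference Galois groups, is due to Casale and Roques \cite{CR}.

We derive Theorem~\ref{th1} from an algebraic version of the Liouville
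theorem. It needs no completeness of the flows and no regularity of the
level set. Say that the orbit of $x$ is {\bf defined} if $f$ is regular at
each of the points $x,f(x),f^2(x),\dots$

\begin{theorem}\label{th2}
Let $f$ be integrable and let the orbit of $x\in X$ be defined. Then there
exist integers $j\ge0$, $r\ge1$, a connected commutative algebraic group $G$
with $\dim G\le n$, an element $s$ generating a Zariski dense subgroup of
$G$, and a locally closed embedding $\psi:G^\circ\to X$ of a dense Zariski
open set $G^\circ\subset G$, such that
$$
ks\in G^\circ\quad\text{and}\quad f^{j+rk}(x)=\psi(ks)\qquad
\text{for all large }k .
$$
If $X$, $f$, $x$ are defined over an algebraically closed subfield
$\Omega\subset\C$, then $G$, $s$, $\psi$ can be chosen over $\Omega$.
\end{theorem}

Here the orbit may lie entirely in the set where the integrals are dependent
or indeterminate, or where the fields $v_i$ have poles.

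Another widely used test, Halburd's Diophantine integrability \cite{H}, asks
that the logarithmic Weil height $h$ grow polynomially along orbits.
Theorem~\ref{th2} justifies it for all initial data.

\begin{theorem}\label{th3}
Let $f$ be integrable, let $X$ and $f$ be defined over $\overline\Q$, and let
the orbit of $x\in X(\overline\Q)$ be defined. Then
$1+h(f^k(x))\asymp1$, $\log k$, $k$ or $k^2$.
\end{theorem}

In Sections~\ref{DML} and~\ref{corr} we also prove the dynamical
Mordell--Lang property for integrable maps, and polynomial growth of the
number of images for integrable multivalued maps.

Let us explain where the difficulty lies. The usual proof of the Liouville
theorem uses the completeness of the fields $v_i$. In the complex domain
they are in general incomplete, and a level set may even be of general type,
as the curve $p^2+x^5=1$ is. So the problem is to control the singularities.
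The same problem arises for the topological entropy of integrable flows.
Kruglikov and Matveev \cite{KM} solved it for strictly non-proportional
geodesically equivalent metrics. For real-analytic flows it was solved
recently by Chen and Jiang \cite{CJ} and by Liu, Liu and Zhang \cite{LLZ}.
These results concern compact real energy levels and do not bound degrees.

The second step of our plan adapts an idea from \cite{KM}. There, the regular dynamics is a
translation, and each singularity either is removable or carries a
lower-dimensional system of the same class. In our setting the Zariski
closure of an orbit replaces the support of an ergodic measure, and the
steps are these.
\begin{enumerate}
\item On a generic level set, an iterate of $f$ covers a translation of a
commutative algebraic group. So its powers have bounded degree along that
level set.
\item The closure of any orbit, singular or not, carries a subsystem with
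the same boundedness property.
\item On a minimal subsystem the remaining singularities are removed by a
birational change of the model. It is then enough to study heights on a
group.
\end{enumerate}

\section{Geometry behind the integrability}

Unless we say otherwise, topological terms refer to the Zariski topology.
Products of projective varieties carry the Segre embedding. The degree of a
closed set is the sum of the degrees of its irreducible components, and we
use the B\'ezout inequality $\deg(V\cap W)\le\deg V\cdot\deg W$, see
\cite{Fu}. By $\Gr(g)$ we denote the closure of the graph of a rational map
$g$. Over the open set where $g$ is regular, it is the graph in the usual
sense.

\subsection{Closed 1-forms and commutative groups}

We need the generalized Albanese map of Serre and Faltings--W\"ustholz.

\begin{theorem}[\cite{S1,FW}]\label{alb}
Let $\omega_1,\dots,\omega_n$ be closed regular $1$-forms on a smooth
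irreducible affine complex variety $Y$. Then there are a connected
commutative algebraic group $G$, a morphism $\alpha:Y\to G$ and invariant
$1$-forms $\theta_i$ on $G$ with $\omega_i=\alpha^*\theta_i$.
\end{theorem}

We recall the reason. The Albanese map of $Y$ to a semi-abelian variety $S$
induces an isomorphism on $H^1(\cdot,\C)$. Since $Y$ is affine, this map lifts
to the universal vector extension $S^\natural$. The invariant $1$-forms on
$S^\natural$ represent all classes in $H^1(S^\natural,\C)=H^1(S,\C)$, see
\cite[\S10.1]{De}. So $\omega_i$ differs from the pull-back of an invariant
form by a form with zero periods, which is the differential of a regular
function. These $n$ functions complete the map to $G=S^\natural\times\Ga^n$.

The next lemma uses a classical argument with invariant forms; compare
\cite{Ax} and, for curves, \cite{HI}.

\begin{Lemma}\label{rigid}
Let $Y$ be a smooth quasi-projective variety of pure dimension $n$, and let
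$\omega_1,\dots,\omega_n$ be closed regular $1$-forms giving a basis of every
cotangent space. Then there are a dense open set $Y'\subset Y$, a connected
commutative algebraic group $G$ and a morphism $\alpha:Y'\to G$ with finite
fibres which has the following property. If $T$ is smooth and irreducible,
and morphisms $a,b:T\to Y'$ satisfy $a^*\omega_i=b^*\omega_i$ for all $i$,
then $\alpha\circ b-\alpha\circ a$ is constant.
\end{Lemma}

\begin{proof}
Apply Theorem~\ref{alb} to a non-empty affine open subset of each component of
$Y$, and let $Y'$ be the union of these subsets. Take the product of the
groups, map each component to its own factor, and add up the invariant forms.
We get $\alpha:Y'\to G$ with $\omega_i=\alpha^*\theta_i$.

Call a connected closed subgroup of $G$ {\it null} if all $\theta_i$ restrict
to zero on it. The sum of two null subgroups is null, so there is a largest
one. The forms $\theta_i$ descend to the quotient by it. Replacing $G$ by this
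quotient, we may assume that the only null subgroup is $0$. Since the forms
$\alpha^*\theta_i$ span the cotangent spaces, $\alpha$ is an immersion and has
finite fibres.

Put $\beta=\alpha\circ b-\alpha\circ a$. As $G$ is commutative,
$\beta^*\theta_i=b^*\omega_i-a^*\omega_i=0$. Fix $t_0\in T$. By
\cite[I.2.2]{Bo}, the set $\beta(T)-\beta(t_0)$ generates a connected closed
subgroup $G_1$, and for suitable $l$ and suitable signs the map
$$
T^l\to G_1,\qquad
(t_1,\dots,t_l)\mapsto\sum_\nu\pm\bigl(\beta(t_\nu)-\beta(t_0)\bigr)
$$
is onto. This map is a submersion at some point, and it pulls each $\theta_i$
back to zero. Hence $\theta_i|_{G_1}$ vanishes at one point, and by invariance
everywhere. So $G_1=0$, and $\beta$ is constant.
\end{proof}

\subsection{Generic level sets}\label{gen}

Let $f$ be integrable. Fix a countable algebraically closed field
$E\subset\C$ over which $X$, $f$, $F_j$, $v_i$ are defined. A point of $X$ is
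{\bf generic} if it lies in no proper closed subset defined over $E$. Generic
points are dense in the Euclidean topology, and any two of them are conjugate
under $\operatorname{Aut}(\C/E)$. At a generic point, $f$ is a local
biholomorphism, and its value is again generic.

Let $U\subset X$ be a dense open smooth subset, defined over $E$, on which
$F=(F_1,\dots,F_{N-n})$ is a submersion and the $v_i$ are regular and
independent. For generic $x$ put
\begin{equation}\label{Y}
Y=\{y\in U:\ F(y)=F(x)\}.
\end{equation}
This is a smooth variety of pure dimension $n$ containing the orbit of $x$.
The fields $v_i$ form a frame on $Y$. They commute, so the dual coframe
$\omega_1,\dots,\omega_n$ consists of closed forms.

\begin{Lemma}\label{generic}
There are an iterate $g=f^m$ and a number $D$ with the following property.
For every generic $x$ and every $k\ge1$ there is an irreducible closed
subvariety $\Gamma_k(x)\subset\Gr(g^k)$, of dimension $n$ and degree at most
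$D$, which contains the points $(g^i(x),g^{i+k}(x))$ for all $i\ge0$.
\end{Lemma}

\begin{proof}
For given $m$ and $D$ the assertion is invariant under
$\operatorname{Aut}(\C/E)$, so it suffices to prove it for one generic point.

The map $f$ sends each component of $Y$ containing a generic point dominantly
to a component of the same kind. There are finitely many components. So,
after moving $x$ along its orbit, we may assume that some iterate $g=f^m$ maps
the component $Y_0\ni x$ dominantly to itself. By (\ref{int}),
$g^*\omega_i=\omega_i$ on $Y_0$.

Apply Lemma~\ref{rigid} to $Y_0$. Take for $T$ the open subset of $Y'$ where
$g$ is regular with values in $Y'$, and take $a=\mathrm{id}$, $b=g$. We obtain
an element $s\in G$ with $\alpha\circ g=\alpha+s$. Hence
\begin{equation}\label{transl}
\alpha\circ g^k=\alpha+ks
\end{equation}
as rational maps on $Y_0$.

Put $\Gamma_k(x)=\Gr(g^k|_{Y_0})\subset X\times X$. Only the bound on the
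degree needs proof. Consider the morphism
$$
\delta:Y'\times Y'\to G,\qquad\delta(y,y')=\alpha(y')-\alpha(y).
$$
Its fibres have dimension at most $n$, because $\alpha$ has finite fibres. By
(\ref{transl}), $\Gamma_k(x)$ is therefore the closure of a component of
$\delta^{-1}(ks)$. Let $\overline G$ be a projective closure of $G$, and let
$\Delta\subset X\times X\times\overline G$ be the closure of the graph of
$\delta$. Then $\Gamma_k(x)\times\{ks\}$ is a component of
$\Delta\cap(X\times X\times\{ks\})$. By the B\'ezout inequality we can take
$D=\deg\Delta\cdot\deg(X\times X)$.
\end{proof}

\section{Description of singular orbits}

In this section $x$ is any point whose orbit is defined.

\subsection{The subsystem carried by an orbit}

The forms $\omega_i$ may have no limit on a singular level set. The bound of
Lemma~\ref{generic}, however, passes to the limit. We use the compactness of
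Chow varieties in the following form, see \cite{Ch}. A sequence of irreducible
$n$-dimensional subvarieties of a complex projective space, of degree at most
$D$, has a subsequence converging in the Hausdorff metric to an algebraic set
of pure dimension $n$ and degree at most $D$.

\begin{Lemma}\label{sing}
There are a point $z$ of the orbit of $x$, an irreducible closed subvariety
$Z\ni z$ with $\dim Z\le n$, and an iterate of $f$ which restricts to a
birational map $\varphi:Z\dto Z$, such that
\begin{enumerate}
\item for every $p\ge1$, the orbit of $z$ under $\varphi^p$ is dense in $Z$;
\item the degrees of $\Gr(\varphi^k)$, $k\ge1$, are bounded.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $g$ and $D$ be as in Lemma~\ref{generic}. Among the closures of the sets
$\{g^{l+qi}(x):i\ge0\}$, where $l\ge0$ and $q\ge1$, choose a minimal one.
Call it $Z$, and put $z=g^l(x)$. By minimality, every infinite subprogression
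of $\{l+qi\}$ gives a dense subset of $Z$.

The map $g^q$ is regular on a dense open subset of $Z$, and it maps this
subset onto a dense subset of $Z$. Hence it permutes the components of $Z$. A
component containing $z$ then contains all points of some subprogression, so
it equals $Z$. Thus $Z$ is irreducible, $\varphi=g^q|_Z$ is dominant, and the
first statement holds.

Fix $k$, and take generic points $x_\nu$ converging to $x$ in the Euclidean
topology. After passing to a subsequence, $\Gamma_{qk}(x_\nu)$ converges to an
algebraic set $W\subset\Gr(g^{qk})$ of dimension $n$ and degree at most $D$.
All iterates of $g$ are continuous at $x$. Therefore $W$ contains
$(g^i(x),g^{i+qk}(x))$ for all $i\ge0$. The points with $i=l,l+q,\dots$ are
dense in $\Gr(\varphi^k)$, so
$$
\Gr(\varphi^k)\ \subset\ W\cap(Z\times X)\ \subset\
\Gr(g^{qk})\cap(Z\times X).
$$
The first and the last set coincide over the open set where $g^{qk}$ is
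regular, and this open set contains $z$. Hence $\Gr(\varphi^k)$ is an
irreducible component of $W\cap(Z\times X)$. It follows that $\dim Z\le n$ and
$$
\deg\Gr(\varphi^k)\le D\cdot\deg(Z\times X).
$$
Finally, if a general point of $Z$ has $d$ preimages under $\varphi$, then
$\deg\Gr(\varphi^k)\ge d^k$. So $d=1$, and $\varphi$ is birational.
\end{proof}

\subsection{Removing the singularities}

The following two results hold over any algebraically closed field of
characteristic zero. The first is Weil's regularization theorem. The second
is the Skolem--Mahler--Lech theorem for algebraic groups.

\begin{theorem}[\cite{W,HZ}]\label{weil}
Let $\varphi$ be a birational self-map of an irreducible projective variety
$Z$ such that the degrees of $\Gr(\varphi^k)$ are bounded. Then there are a
variety $Z'$ with a regular action of an algebraic group $B$, and a birational
map $Z\dto Z'$ which conjugates $\varphi$ to the action of an element $b\in B$.
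\end{theorem}

\begin{theorem}[\cite{CS}]\label{sml}
Let $s$ generate a dense subgroup of a connected commutative algebraic group
$G$. Then a proper closed subset of $G$ contains $ks$ for only finitely many
integers $k$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th2}]
Take $Z$, $z$, $\varphi$ from Lemma~\ref{sing}. Since $Z$ is the closure of a
set of $\Omega$-points, it is defined over $\Omega$. From now on we work over
$\Omega$.

Apply Theorem~\ref{weil}, and let $B_0$ be the identity component of the
closure of the group generated by $b$. It is commutative, and some power
$b^p$ generates a dense subgroup of it.

Let $R$ be a rational function on $Z$ invariant under $\varphi^p$. It takes
the same value at all points of the $\varphi^p$-orbit of $z$ at which it is
regular. These points are dense, so $R$ is constant. Thus $B_0$ has no
non-constant rational invariants on $Z'$. By Rosenlicht's theorem \cite{R} it
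has an open orbit. This orbit is isomorphic to the quotient $G$ of $B_0$ by a
stabilizer, which is a connected commutative algebraic group. Let $s\in G$ be
the image of $b^p$. We have found a birational map $\psi:G\dto Z$ with
$$
\varphi^{pk}\circ\psi=\psi(\,\cdot+ks)\qquad\text{for all }k\ge0 .
$$

Let $G^\circ$ be a dense open set on which $\psi$ is an isomorphism onto an
open subset of $Z$. That subset contains a point $f^j(x)$. Composing $\psi$
with a translation, we may assume that $0\in G^\circ$ and $\psi(0)=f^j(x)$.
Write $\varphi^p=f^r|_Z$. By Theorem~\ref{sml}, $ks\in G^\circ$ for all large
$k$. For such $k$ both sides of the last identity are regular at $0$, and
evaluating them there gives $f^{j+rk}(x)=\psi(ks)$.
\end{proof}

\section{Proof of Theorems~\ref{th1} and~\ref{th3}}

The degree of a map is a height over a function field, so we can prove the
two theorems together. Let $K=\Q$ or $K=\C(X)$. In the second case the places
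of $K$ are the prime divisors $P$ of $X$, with
$\log|u|_P=-\deg P\cdot\operatorname{ord}_Pu$. They are non-archimedean and
satisfy the product formula. Let $h\ge0$ be the logarithmic Weil height on
projective spaces over $\overline K$, and put $H=1+h$. The letter $C$ denotes
constants independent of the points and of the indices $k,l$. We use the
following standard facts, see \cite{BG}.
\begin{itemize}
\item[(H1)] If $\chi:V\to V'$ is a morphism of locally closed subvarieties of
projective spaces, then $H(\chi(y))\le C\,H(y)$ for all $y\in V(\overline K)$.
(Cover $V$ by finitely many open sets on which $\chi$ is given by
polynomials.) In particular, an isomorphism changes $H$ by a bounded factor.
\item[(H2)] An abelian variety carries a N\'eron--Tate height $\hat h\ge0$.
It satisfies $\hat h(ka)=k^2\hat h(a)$, and $(1+\hat h)/H$ lies between two
positive constants. For $K=\Q$ it vanishes only at torsion points.
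\item[(H3)] For $K=\C(X)$, a point of $X(K)$ is a rational map $X\dto X$, and
its height is the degree of this map.
\end{itemize}
Over number fields, the upper bound $O(k^2)$ in the next lemma is due to
Serre \cite{S2}.

\begin{Lemma}\label{height}
Let $G$ be a connected commutative algebraic group over $\overline K$,
embedded in a projective space, and let $s$ generate a dense subgroup of $G$.
Then $H(ks)\asymp1$, $\log k$, $k$ or $k^2$. The rate $\log k$ does not occur
for $K=\C(X)$.
\end{Lemma}

\begin{proof}
By Chevalley's theorem there is a surjective homomorphism $\pi:G\to A$ onto
an abelian variety, with kernel $L=\Gm^{e}\times\Ga^{e'}$. It has sections
locally on $A$, see \cite{R}. Embed $A$ in a projective space, with
coordinates $z_\mu$, so that $\pi$ has a section $\sigma_\mu$ over each affine
chart $A_\mu=\{z_\mu\ne0\}$. To get such an embedding, start from any one.
Choose forms of equal degree whose non-vanishing sets cover $A$ and admit
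sections, and multiply these forms by all the old coordinates.

For $\gamma\in\pi^{-1}(A_\mu)$ put
$t^\mu(\gamma)=\gamma-\sigma_\mu(\pi\gamma)\in L$. With $a=\pi\gamma$ and
$a'=\pi\gamma'$, the group law reads
\begin{equation}\label{law}
t^\kappa(\gamma+\gamma')=t^\mu(\gamma)+t^\nu(\gamma')+c_{\mu\nu\kappa}(a,a'),
\qquad
c_{\mu\nu\kappa}(a,a')=\sigma_\mu(a)+\sigma_\nu(a')-\sigma_\kappa(a+a').
\end{equation}
Here $c_{\mu\nu\kappa}$ is a morphism to $L$ from the closed subvariety
$\{(a,a',a+a')\}$ of $A_\mu\times A_\nu\times A_\kappa$.

For $t\in L$ let $\|t\|$ be the sum of the heights of its coordinates. Then
$\|t+t'\|\le\|t\|+\|t'\|+C$, where $+$ on the left is the group law of $L$.
Put $a_k=k\pi(s)$. For each $k\ge1$ choose a chart $A_{\nu(k)}\ni a_k$, and
write
$$
t_k=t^{\nu(k)}(ks)=(u_k,w_k)\in\Gm^e\times\Ga^{e'} .
$$
Since $\pi^{-1}(A_\mu)\cong A_\mu\times L$, facts (H1), (H2) and formula
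(\ref{law}) give
\begin{equation}\label{est}
H(ks)\asymp1+k^2\hat h(a_1)+\|u_k\|+\|w_k\|,\qquad
\|t_{k+l}-t_k-t_l\|\le C\bigl(1+(k^2+l^2)\hat h(a_1)\bigr).
\end{equation}

{\bf Case 1: $\hat h(a_1)>0$.} For $k\ge2$ we have
$\|t_k\|\le\|t_{\lfloor k/2\rfloor}\|+\|t_{\lceil k/2\rceil}\|+Ck^2$ and
$\lfloor k/2\rfloor^2+\lceil k/2\rceil^2\le\frac59k^2$. By induction
$\|t_k\|=O(k^2)$. Hence $H(ks)\asymp k^2$.

{\bf Case 2: $\hat h(a_1)=0$ and $K=\Q$.} The point $a_1$ is torsion and
generates a dense subgroup of the connected group $A$. So $A=0$ and $G=L$. If
$s=(u,w)$, then $\|ks\|=k\|u\|+\|kw\|$. The last term is zero if $w=0$, and
is $\asymp\log k$ otherwise. This proves the claim.

{\bf Case 3: $\hat h(a_1)=0$ and $K=\C(X)$.} We show that
$\|u_k\|=ck+O(1)$ for some $c\ge0$, and that $\|w_k\|$ is bounded. By
(\ref{est}), it then follows that $H(ks)\asymp1$ or $H(ks)\asymp k$.

On $\Gm^e$, written multiplicatively, $\|uu'\|\le\|u\|+\|u'\|$ and
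$\|u^l\|=|l|\,\|u\|$. By (\ref{est}), $u_{kl}$ is the product of $u_k^l$ and
$l-1$ factors of bounded height. So
$\bigl|\,\|u_{kl}\|-l\|u_k\|\,\bigr|\le Cl$. Exchanging $k$ and $l$ and
comparing the two inequalities, we get
$$
\Bigl|\frac{\|u_k\|}k-\frac{\|u_l\|}l\Bigr|\le\frac Ck+\frac Cl .
$$
Hence $\|u_l\|/l$ has a limit $c$, and $\bigl|\,\|u_k\|-ck\bigr|\le C$.

To bound $w_k$, work over a finite extension of $K$ over which all our data
are defined. Denote by $w^\mu$ the $\Ga^{e'}$-part of $t^\mu$. The
$\Ga^{e'}$-part of $c_{\mu\nu\kappa}$ is given by polynomials in the affine
coordinates of $a$, $a'$, $a+a'$ in the three charts. The coordinates of
$w^\nu-w^\mu$ are regular functions on $A_\mu\cap A_\nu$. So they have the form
$Q(z)/(z_\mu z_\nu)^d$ with $Q$ homogeneous of degree $2d$, and we may use one
$d$ for all of them. For each place $v$, let $B_v$ be the maximum of $1$, of
the $v$-absolute values of the coefficients of all these polynomials, and of
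those of the coordinates of all $w^\mu(s)$ that are defined. Then $B_v=1$ for
all but finitely many $v$.

Fix $v$, and choose $\mu(k)$ so that $|z_{\mu(k)}(a_k)|_v$ is maximal. The
affine coordinates of $a_k$ in this chart have absolute value at most $1$.
Apply (\ref{law}) to $\gamma=ks$ and $\gamma'=s$, in the charts $\mu(k)$,
$\mu(1)$, $\mu(k+1)$. The ultrametric inequality and induction on $k$ give
$|w^{\mu(k)}(ks)|_v\le B_v$. Passing to the chart $\nu(k)$, which does not
depend on $v$, we obtain
$$
\max(1,|w_k|_v)\le B_v
\left(\frac{\max_\mu|z_\mu(a_k)|_v}{|z_{\nu(k)}(a_k)|_v}\right)^d .
$$
Take logarithms and sum over $v$. By the product formula,
$\|w_k\|\le C\,H(a_k)$. This is bounded, because $\hat h(a_k)=0$.
\end{proof}

\begin{Lemma}\label{orbit}
Let $f$ and $x$ be defined over $\overline K$, let the orbit of $x$ be
defined, and suppose that the conclusion of Theorem~\ref{th2} holds over
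$\overline K$. Then $H(f^k(x))\asymp H(ks)$.
\end{Lemma}

\begin{proof}
Put $H_i=H(f^i(x))$. Applying (H1) to $\psi$ and its inverse, we get
$H_{j+rk}\asymp H(ks)$. Applying (H1) to $f$ on its domain of regularity, we
get $H_{i+1}\le CH_i$, where we may take $C\ge1$. Hence
$$
C^{-r}H_{j+r(k+1)}\le H_i\le C^rH_{j+rk}\qquad\text{for }\
j+rk\le i\le j+r(k+1).
$$
Each of the four rates of Lemma~\ref{height} changes only by a bounded factor
under a linear change of the index. The claim follows.
\end{proof}

Theorem~\ref{th3} follows from Theorem~\ref{th2} with $\Omega=\overline\Q$ and
from Lemmas~\ref{height} and~\ref{orbit}.

\begin{proof}[Proof of Theorem~\ref{th1}]
Let $K=\C(X)$, and extend the scalars from $\C$ to $\overline K$. The relations
(\ref{int}) and the independence conditions persist. As an abstract field,
$\overline K$ is isomorphic to $\C$, so Theorem~\ref{th2} applies to the
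extended map.

Let $\eta\in X(K)$ be the point given by the identity map of $X$. Its orbit is
defined, because all iterates of $f$ are dominant. By (H3),
$h(f^k(\eta))=\deg f^k\ge1$. Lemmas~\ref{height} and~\ref{orbit} now give
$\deg f^k\asymp1$, $k$ or $k^2$.

It remains to show that $f$ is birational. Let $\ell_1,\ell_2$ be the
pull-backs of the hyperplane class under the two projections of $\Gr(f^k)$,
and put $d_p(k)=\ell_1^{N-p}\ell_2^p$. Then $d_0(k)=\deg X\ge1$ and
$d_1(k)=\deg f^k$. The Khovanskii--Teissier inequalities
$d_{p-1}d_{p+1}\le d_p^2$ give $d_p(k)\le d_1(k)^p=O(k^{2p})$. Thus all
dynamical degrees $\lim d_p(k)^{1/k}$ equal $1$. For $p=N$ this limit is the
number of preimages of a general point, so $f$ is birational.
\end{proof}

\section{Returns of an orbit to a subvariety}\label{DML}

The dynamical Mordell--Lang conjecture predicts the conclusion of the next
corollary for all rational maps in characteristic zero. For \'etale
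endomorphisms it was proved in \cite{BGT}. Integrable maps may have
indeterminacy points and may contract divisors.

\begin{Cor}
Let $f$ be integrable, let the orbit of $x$ be defined, and let $V\subset X$
be closed. Then $\{k:f^k(x)\in V\}$ is the union of a finite set and finitely
many arithmetic progressions.
\end{Cor}

\begin{proof}
Use the notation of Theorem~\ref{th2}, and fix $0\le i<r$. Let
$G_i\subset G^\circ$ be the preimage under $\psi$ of the domain of regularity
of $f^i$. It is open and contains $ks$ for all large $k$. The set
$\{\gamma\in G_i:f^i(\psi(\gamma))\in V\}$ is closed in $G_i$. If it equals
$G_i$, then $f^{i+j+rk}(x)\in V$ for all large $k$. Otherwise, by
Theorem~\ref{sml}, this happens for only finitely many $k$.
\end{proof}

\section{Multivalued integrable maps}\label{corr}

Many classical integrable maps, such as the complexified billiard in an
ellipsoid, are multivalued. By a {\bf correspondence} we mean a closed set
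$\Gamma\subset X\times X$ each of whose components has dimension $N$ and
projects onto both factors. We call it integrable if there are $F_j$ and $v_i$
as in Definition~\ref{def} such that (\ref{int}) holds for all its local
branches at general points. Veselov \cite{V2} related the integrability of a
correspondence to polynomial growth of the number of images of a point under
iteration. Lemma~\ref{rigid} gives this growth without any assumption on the
level sets. We choose the field $E$ of Section~\ref{gen} so that $\Gamma$ is
defined over it.

\begin{theorem}
For an integrable correspondence, the number of distinct points reached from
a generic point in $k$ steps is bounded by a polynomial in $k$.
\end{theorem}

\begin{proof}
This number is the same for all generic points. Suppose that $y$ is generic
and $(y,y')\in\Gamma$. Then $y'$ is generic, the fields $E(y)$ and $E(y')$ have
the same algebraic closure, and near $(y,y')$ the set $\Gamma$ is the graph of
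a biholomorphism satisfying (\ref{int}).

Take the level set (\ref{Y}) of a generic point $x$, and the map
$\alpha:Y'\to G$ of Lemma~\ref{rigid}. Let $T_1,\dots,T_l$ be those components
of $\Gamma\cap(Y'\times Y')$ which contain a pair of generic points. Near such
a pair the two pull-backs of each $\omega_i$ to $T_\nu$ agree. Hence they agree
on the whole smooth locus of $T_\nu$. By Lemma~\ref{rigid},
$\alpha(y')-\alpha(y)$ is a constant $s_\nu$ on $T_\nu$.

Let $E'\supset E$ be a countable algebraically closed field over which $Y$ and
$Y'$ are defined. Replace $x$ by a point of the same component of $Y$ having
transcendence degree $n$ over $E'$. This point is again generic. All its images
also have transcendence degree $n$ over $E'$, so they lie in $Y'$. Therefore
the points reached in $k$ steps lie in the fibres of $\alpha$ over the points
$$
\alpha(x)+k_1s_1+\dots+k_ls_l,\qquad k_\nu\ge0,\quad k_1+\dots+k_l=k .
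$$
There are at most $(k+1)^l$ such points, and the fibres of $\alpha$ have
uniformly bounded cardinality.
\end{proof}

\end{document}
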